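\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\lay}{\operatorname{lay}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}

\title{Limit shapes for convex hull peeling of quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

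\begin{document}
\maketitle

\begin{abstract}
Let $P$ be the vertex set of a Penrose tiling or, more generally, a planar cut-and-project set with regular windows and with internal space of dimension at most two. Take the points of $P$ in a dilated convex body $nK$, and repeatedly delete the vertices of their convex hull. It is shown that after $ctn^{4/3}$ steps the hull, divided by $n$, converges to the image of $K$ at time $t$ under the affine curve-shortening flow. The constant $c$ depends only on $P$. An asymptotic formula for the number of layers follows. For an internal space of any dimension, the same holds for all but countably many members of an increasing family of windows. The proof rests on Shah's theorem on expanding translates of orbits of a subgroup in a homogeneous space of a larger group.
\end{abstract}

\section{Introduction}

For a finite set $S\subset\RR^2$ put $S_0=S$, and let $S_{j+1}$ be obtained from $S_j$ by deleting the vertices of $\conv S_j$. Points in the relative interior of an edge are kept. The least $j$ with $S_j=\emptyset$ is the \emph{layer number} $\lay(S)$.

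Dalal~\cite{Dalal} showed that $N$ random points in a disc have on the order of $N^{2/3}$ layers. Har-Peled and Lidick\'y~\cite{HL} found the same order for a square piece of $\ZZ^2$, and Yan~\cite{Yan} has recently determined the order for grids of all dimensions. Eppstein, Har-Peled and Nivasch~\cite{EHN} observed experimentally that the layers of a fine grid follow the affine curve-shortening flow, and conjectured that this is so in the limit. Rote, R\"uber and Saghafian~\cite{RRS} proved it for parabolas with a vertical axis. For Poisson points the corresponding theorem is due to Calder and Smart~\cite{CS}. Even spacing alone does not force such behaviour: Choi, Joo and Kim~\cite{CJK} showed that $N$ evenly distributed points have $O(N^{3/4})$ layers, and that this order is attained. These works leave open the following question, which is the aperiodic counterpart of the conjecture in~\cite{EHN}.

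\begin{question}\label{que}
Let $P$ be a quasicrystal, for instance the vertex set of a Penrose tiling. How many layers does a large convex piece of $P$ have, and do the layers have a limit shape?
\end{question}

The proof in~\cite{CS} depends on independence, and the one in~\cite{RRS} on an explicit periodic polygon. Neither is available for a quasicrystal. To our knowledge no limit shape has been established for any deterministic aperiodic set, and for the Penrose tiling even the order of the layer number was not known. In this paper we answer the question by means of homogeneous dynamics. First we need some definitions.

Let $m\ge0$, and write points of $\RR^2\times\RR^m$ as $z=(\bar z,z^*)$. Throughout, $\Delta$ is a lattice in $\RR^{2+m}$ whose projection to $\RR^m$ is dense, and $z_1,\dots,z_q\in\RR^{2+m}$ are fixed.

\begin{definition}
A \emph{system of windows} is a tuple $W=(W_1,\dots,W_q)$ of bounded Borel subsets of $\RR^m$ with nonempty interiors. It is \emph{regular} if the $\omega$-neighbourhood of each $\partial W_\nu$ has volume $O(\omega)$ as $\omega\to0$. The associated \emph{cut-and-project set} is
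\[
P(W)=\bigcup_{\nu=1}^q\{\bar z: z\in\Delta+z_\nu,\ z^*\in W_\nu\}.
\]
\end{definition}

Polytopes and convex bodies are regular windows. The case $m=0$ gives all periodic point sets, with arbitrary positions of the points in the unit cell. No Diophantine condition is imposed on $\Delta$ or on the $z_\nu$.

Under the \emph{affine curve-shortening flow} the boundary of a convex body moves inwards with normal speed $\kappa^{1/3}$, where $\kappa$ is the curvature. Let $K$ be a compact convex set with nonempty interior. By Andrews~\cite{And96,And00} there is a unique solution $K(t)$, $0<t<t_K$, which has smooth boundary of positive curvature, tends to $K$ as $t\to0$, and tends to a point as $t\to t_K$. We put $K(0)=K$. For $\lambda>0$ the family $\lambda K(\lambda^{-4/3}t)$ is again a solution. The closed unit disc is denoted by $B$; we have $t_B=3/4$.

\begin{definition}\label{def:follows}
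A set $P\subset\RR^2$ \emph{follows the flow with constant} $c\in(0,\infty)$ if, for every $K$ as above and every $t_1<t_K$, the sets $A=(P-x)\cap nK$ satisfy
\[
n^{-1}\conv A_{\lfloor ctn^{4/3}\rfloor}\to K(t)
\qquad\mbox{and}\qquad
n^{-4/3}\lay(A)\to c\,t_K
\qquad\mbox{as $n\to\infty$},
\]
uniformly in $x\in\RR^2$ and $t\in[0,t_1]$. The first limit is in the Hausdorff metric.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $m\le2$ and that $W$ is regular. Then $P(W)$ follows the flow with some constant $c$.
\end{theorem}

The theorem covers the usual planar quasicrystals with fivefold, eightfold and twelvefold symmetry and polygonal windows (see~\cite[Chapter~7]{BG}). In particular we get the following.

\begin{corollary}\label{cor:penrose}
There is a constant $c$ such that the vertex set of every rhombic Penrose tiling with unit edges follows the flow with constant $c$. Thus the vertices in any disc of radius $n$ have $(3c/4+o(1))\,n^{4/3}$ layers.
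\end{corollary}

In the next result the dimension $m$ is arbitrary, and nothing is assumed about the boundaries of the windows.

\begin{theorem}\label{thm:family}
Let $W(s)$, $s>0$, be systems of windows such that the closure of $W_\nu(s)$ lies in the interior of $W_\nu(s')$ whenever $s<s'$. Then for all but countably many $s$, the set $P(W(s))$ follows the flow with some constant.

Moreover, for every system $W$ and every $K$, the quantity $n^{-4/3}\lay(P(W)\cap nK)$ lies between two positive constants for all large $n$.
\end{theorem}

\begin{remark}
We do not compute $c$. We also do not know whether exceptional values of $s$ really occur for regular windows with $m\geq3$. The square grid is the case $m=0$, $q=1$, in which theorem~\ref{thm:main} is the statement conjectured in~\cite{EHN} for bounded regions. The difficulties addressed here are those which a lattice does not present. Two nearby lattices differ by a small linear map, and a translate of a lattice is a bounded displacement of it. Both facts fail for quasicrystals.
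\end{remark}

The proof goes as follows. Near a boundary point of $nK$ with normal $\xi$, peeling takes place in a long thin cap. Making this cap round replaces $P$ by $a(r)k_\xi^{-1}P$, where $k_\xi$ is a rotation and $a(r)$ is a large diagonal element of $G=\SL_2(\RR)$. As $\xi$ varies we obtain an expanding translate of a circle in a space of cut-and-project sets. This space, introduced by Marklof and Str\"ombergsson~\cite{MS}, is homogeneous under a group $L$ which is in general larger than $G$. By the theorem of Shah~\cite{Shah}, the translates are equidistributed in it.

In section~3 we combine this with the invariance argument from the proof of \cite[Theorem~1.4]{Shah}. The outcome is that a property which holds with positive probability at infinitely many scales holds, at one of finitely many scales, in almost all directions. In section~4 we show that the speed of peeling is insensitive to the position of the cap in $P$. In section~5 the layers are compared with many translates of a smooth solution of the flow, and a counting argument shows that not all the first contacts can occur in exceptional directions. In section~6 a contact in a good direction is shown to be impossible, unless the solution moves at the correct speed. Comparison with smooth barriers is standard for monotone schemes~\cite{BS}, and was applied to peeling in~\cite{CS}. The counting argument is a discrete analogue of the sliding proof of the Alexandrov--Bakelman--Pucci estimate.

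\section{Some elementary observations on peeling}

\begin{lemma}\label{lem:peel}
Let $S$ and $S'$ be finite subsets of $\RR^2$.
\begin{enumerate}
\item If $S\subset S'$, then $S_j\subset S'_j$ for all $j$.
\item If $S=P\cap C$ with $C$ convex, then $S_j=P\cap\conv S_j$ for all $j$.
\item If $|S'\setminus S|\le N$, then $\conv S'_{j+N}\subset\conv S_j$ for all $j$.
\item Let $H$ be a closed half-plane with interior $H^\circ$. Suppose that $S\cap H\subset S'$, and that $(\conv S)\cap\partial H\subset\conv S'_j$ for all $j<T$. Then $S_T\cap H^\circ\subset S'_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $S$ which is not a vertex of $S$ is not a vertex of any larger set. This gives (1). A vertex does not lie in the hull of the other points, and this gives (2).

For (3) (cf.~\cite{Dalal}) it is enough to treat $S'=S\cup\{p\}$ and $N=1$. Let $i$ be the index for which $p$ is a vertex of $S'_i$. For $j<i$ the sets $S_j$ and $S'_j$ have the same hull, and $S'_i=S_i\cup\{p\}$. Hence $S'_{i+1}\subset S_i$, and by (1) we have $S'_{j+1}\subset S_j$ for all $j\ge i$.

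For (4), suppose that $j<T$ and $S_j\cap H^\circ\subset S'_j$. The set $(\conv S_j)\cap H$ is the hull of $S_j\cap H^\circ$ and $(\conv S_j)\cap\partial H$, so it lies in $\conv S'_j$. A point of $S_{j+1}\cap H^\circ$ is the midpoint of a nondegenerate segment in $(\conv S_j)\cap H$. It is therefore not a vertex of $S'_j$, and so belongs to $S'_{j+1}$.
\end{proof}

\section{Expanding translates in the space of cut-and-project sets}

\begin{notation}
The group $\SL_{2+m}(\RR)\ltimes(\RR^{2+m})^q$ acts on $q$-tuples of cosets of a common lattice: the element $(g,w_1,\dots,w_q)$ sends the $\nu$-th coset $Z_\nu$ to $gZ_\nu+w_\nu$. The stabiliser of $y_0=(\Delta+z_\nu)_\nu$ is a lattice in this group. Let $G=\SL_2(\RR)$ be embedded through its action on the first factor of $\RR^2\times\RR^m$, and put $Y=\overline{Gy_0}$.

For $y\in Y$ we write $\Delta(y)$ for its lattice, $Z_\nu(y)$ for its cosets, and $P(y,W)$ for the cut-and-project set formed from them. Then $P(gy,W)=gP(y,W)$ for $g\in G$.

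Put $a(r)=\operatorname{diag}(r^{-1},r)$. For a unit vector $\xi$, let $k_\xi$ be the rotation with $k_\xi(-e_2)=\xi$. Let $\sigma$ be the normalised arc length on the unit circle.
\end{notation}

\begin{theorem}[Ratner, Shah]\label{thm:shah}
There is a connected closed subgroup $L\supset G$ such that $Y=Ly_0$, and $Y$ carries an $L$-invariant probability measure $\mu$ which is $G$-ergodic. As $r\to\infty$, the image of $\sigma$ under $\xi\mapsto a(r)k_\xi^{-1}y_0$ converges to $\mu$. In particular, for every open set $O\subset Y$,
\[
\liminf_{r\to\infty}\sigma\{\xi:a(r)k_\xi^{-1}y_0\in O\}\ge\mu(O).
\]
\end{theorem}

\begin{proof}
The first assertion is Ratner's orbit closure theorem~\cite{Ratner}. The second is \cite[Corollary~1.2]{Shah}, applied to the symmetric subgroup $\operatorname{SO}(2)$ of $G$ and the dense orbit $Gy_0$ in $Y$.
\end{proof}

For the Penrose tiling $L$ is isomorphic to $\SL_2(\RR)\times\SL_2(\RR)$; see~\cite{MS}.

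\begin{notation}
For $D\ge1$ and large $n$, divide the unit circle into $\lceil n^{2/3}/D\rceil$ equal half-open arcs. A union $\Omega$ of such arcs with $\sigma(\Omega)\le\delta$ is called \emph{$(\delta,D)$-thin}.
\end{notation}

\begin{proposition}\label{prop:directions}
Let $\ell_i\to\infty$, and let $O_i\subset Y$ be open sets with $\inf_i\mu(O_i)>0$. Let a neighbourhood $\cU$ of $e$ in $G$, a compact set $J\subset(0,\infty)$, and numbers $\delta>0$, $D\ge1$ be given. Then there is a finite set $I$ of indices with the following property. For all large $n$ there is a $(\delta,D)$-thin set $\Omega$ such that, for every $\xi\notin\Omega$ and every $\kappa\in J$,
\[
a\big((n/\kappa\ell_i)^{1/3}\big)\,k_\xi^{-1}y_0\in\cU O_i\qquad\mbox{for some $i\in I$.}
\]
\end{proposition}

\begin{proof}
Choose an open neighbourhood $\cV$ of $e$ with $\cV^3\subset\cU$, and put $a_i=a(\ell_i^{1/3})$.

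\begin{claim}\label{claim:full}
For every $i_0$ the set $\bigcup_{i\ge i_0}a_i\cV O_i$ has full measure.
\end{claim}

Let $\psi$ be a continuous probability density on $G$ with compact support in $\cV$, and put $f_i=\psi*1_{O_i}$. Then $0\le f_i\le1$, $\int f_i\,d\mu=\mu(O_i)$, and $f_i$ vanishes outside $\cV O_i$. Let $f$ be a weak limit in $L^2(\mu)$ of a subsequence of the translates $a_if_i$. Let $U$ be the one-parameter unipotent subgroup such that $u_i=a_i^{-1}ua_i\to e$ for $u\in U$. Then
\[
\|ua_if_i-a_if_i\|_\infty=\|u_if_i-f_i\|_\infty\le\|u_i\psi-\psi\|_{L^1(G)}\to0 .
\]
Thus $f$ is $U$-invariant. By Moore's theorem~\cite{Moore} it is $G$-invariant, and so it is a constant, which is at least $\inf_i\mu(O_i)$. But $f$ vanishes almost everywhere outside the set in the claim. This proves the claim.

Choose $\kappa_1,\dots,\kappa_N\in J$ such that for each $\kappa\in J$ some $a((\kappa_j/\kappa)^{1/3})$ lies in $\cV$. Put $r=(n/\kappa\ell_i)^{1/3}$. If $\xi$ and $\xi'$ belong to the same arc, then the off-diagonal entries of $a(r)k_\xi^{-1}k_{\xi'}a(r)^{-1}$ are at most $2\pi D(\kappa\ell_i)^{-2/3}$ in absolute value once $r\geq1$, and its diagonal entries tend to $1$ as $n\to\infty$. So there is $i_0$ such that this matrix lies in $\cV$ for each $i\ge i_0$, all $\kappa\in J$, and all large $n$.

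By claim~\ref{claim:full} there is a finite set $I$ of indices $i\ge i_0$ such that the open set $O=\bigcup_{i\in I}a_i\cV O_i$ has measure greater than $1-\delta/N$. By theorem~\ref{thm:shah}, for large $n$ the directions $\xi'$ with
\[
a\big((n/\kappa_j)^{1/3}\big)k_{\xi'}^{-1}y_0\in O\qquad\mbox{for all $j$}
\]
have measure greater than $1-\delta$. Let $\Omega$ be the union of the arcs which contain no such $\xi'$.

Given $\xi\notin\Omega$ and $\kappa\in J$, take such a $\xi'$ in the arc of $\xi$, and take $j$ with $a((\kappa_j/\kappa)^{1/3})\in\cV$. For some $i\in I$ we have $a((n/\kappa_j\ell_i)^{1/3})k_{\xi'}^{-1}y_0\in\cV O_i$. Replacing $\kappa_j$ by $\kappa$, and then $\xi'$ by $\xi$, multiplies this point by two elements of $\cV$.
\end{proof}

\subsection*{Counting points and edges}

Call a lattice in $\RR^{2+m}$ \emph{$(\rho,\omega)$-dense} if the translates by its vectors of the box $C=\{|\bar z|<\rho,\ |z^*|<\omega\}$ cover $\RR^{2+m}$. This is an open condition on the lattice. It implies that $C$ contains a fundamental domain. Hence, if $V$ denotes the covolume, then for every coset $Z$ and every bounded Borel set $X$,
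\begin{equation}\label{eq:count}
\vol\{z:z+C\subset X\}\le V\cdot|Z\cap X|\le\vol(X+C).
\end{equation}

\begin{lemma}\label{lem:dense}
For each $\omega>0$ the lattice $\Delta$ is $(\rho,\omega)$-dense for all large $\rho$. Also, for $\rho>0$ and $0<\omega\le1$,
\[
\mu\{y:\Delta(y)\mbox{ is not $(\rho,\omega)$-dense}\}=O(\rho^{-2}\omega^{-m}).
\]
\end{lemma}

\begin{proof}
The covering radius of a lattice, multiplied by the length of the shortest nonzero vector of the dual lattice, is bounded in terms of the dimension \cite[Chapter~XI]{Cassels}. So for a suitable $C_0\geq1$, a lattice which is not $(\rho,\omega)$-dense has a nonzero dual vector $z$ with
\begin{equation}\label{eq:dual}
|\bar z|<\rho'=C_0/\rho,\qquad |z^*|<\omega'=C_0/\omega .
\end{equation}
Since $\Delta$ projects densely to $\RR^m$, no nonzero vector of its dual $\Delta^\perp$ has $\bar z=0$. The first assertion follows from the discreteness of $\Delta^\perp$.

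The set $O$ of those $y$ for which $\Delta(y)^\perp$ has a nonzero vector satisfying (\ref{eq:dual}) is open. The dual of $a(r)k_\xi^{-1}\Delta$ is $a(r)^{-1}k_\xi^{-1}\Delta^\perp$. For a given nonzero $z\in\Delta^\perp$, the inequality $|a(r)^{-1}k_\xi^{-1}\bar z|<\rho'$ requires $|\bar z|<\rho'r$, and it holds for a set of $\xi$ of measure $O(\rho'/(r|\bar z|))$. For $R\ge1$ there are $O(R^2\omega'^m)$ vectors of $\Delta^\perp$ with $|\bar z|\le R$ and $|z^*|<\omega'$. The finitely many with $|\bar z|<1$ contribute $o(1)$ as $r\to\infty$. Summing over the others in dyadic ranges of $|\bar z|$, we get
\[
\sigma\{\xi:a(r)k_\xi^{-1}y_0\in O\}=O(\rho'^2\omega'^m)+o(1).
\]
Now apply theorem~\ref{thm:shah}.
\end{proof}

In particular, every cut-and-project set meets all discs of some fixed radius. Clearly it also has boundedly many points in each unit disc. The next lemma is a localised form of Jarn\'\i k's bound~\cite{Jarnik}.

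\begin{lemma}\label{lem:edges}
Let $W$ and $\rho>0$ be given. There is a constant $C_1$ with the following properties.
\begin{enumerate}
\item For $n\ge1$, a convex polygon of diameter at most $\rho n$ with vertices in $P(W)$ has at most $C_1n^{2/3}$ edges.
\item For each $\delta\in(0,1)$ there is $D$ such that, for all large $n$, at most $C_1\delta^{1/3}n^{2/3}$ edges of such a polygon have their outer normal in a given $(\delta,D)$-thin set $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\ge1$. At most $\pi\rho n^{2/3}/R$ edges are longer than $Rn^{1/3}$. The other edges, oriented anticlockwise, are distinct vectors $\bar z$, where $z$ lies in one of the $q^2$ cosets $\Delta+z_\nu-z_{\nu'}$ and in the cylinder
\[
X=\{z: |\bar z|\le Rn^{1/3},\ |z^*|\le R_0\}.
\]
Here $R_0\geq 1$ depends only on $W$. Taking $R=1$ gives (1).

For (2) take $R=\delta^{-1/3}$, and fix one of the cosets. By lemma~\ref{lem:dense} and (\ref{eq:count}), it has $(1+o(1))\vol(X)/V$ points in $X$. For an arc $I$ of the partition, let $X_I$ be the convex part of $X$ where $\bar z$ is a positive multiple of $k_\xi e_1$ for some $\xi\in I$. An edge with outer normal in $I$ corresponds to a point of $X_I$.

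Put $r=n^{1/3}D^{-1/2}$. For $\xi\in I$ and large $n$, the set $a(r)k_\xi^{-1}X_I$ is the product of a ball of radius $R_0$ with a convex planar set containing a disc of radius $R\sqrt D/10$. Suppose that $a(r)k_\xi^{-1}\Delta$ is $(\delta R\sqrt D/10,\delta)$-dense. Then by (\ref{eq:count}) the coset has at least $(1-\delta)^{2+m}\vol(X_I)/V$ points in $X_I$.

By lemma~\ref{lem:dense} and theorem~\ref{thm:shah}, if $D$ is large enough, then for large $n$ all but a proportion $\delta$ of the arcs contain such a $\xi$. Hence the sets $X_I$ with $I\not\subset\Omega$ contain all but a proportion $O(\delta)$ of the points of the coset in $X$. The remaining points number $O(\delta R^2n^{2/3})=O(\delta^{1/3}n^{2/3})$.
\end{proof}

\section{Comparison of nearby configurations and their translates}

The place where the layers touch a barrier is not under our control. We therefore need information about all translates of a configuration at once.

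\begin{notation}\label{not:S}
Write $W\prec W'$ in either of the following cases:
\begin{enumerate}
\item[(a)] the closure of $W_\nu$ lies in the interior of $W'_\nu$ for every $\nu$;
\item[(b)] $m\le2$, $W=W'$, and $W$ is regular.
\end{enumerate}
Put
\[
S(y,\ell,W')=B\cap\ell^{-1}P(y,W').
\]
A set $\tilde S$ is a \emph{$\theta$-copy} of a finite set $S$ if there is a bijection $S\to\tilde S$ which moves each point by at most $\theta$ and maps $S_j$ onto $\tilde S_j$ for every $j$. The support functions of $S_j$ and $\tilde S_j$ then differ by at most $\theta$.
\end{notation}

\begin{proposition}\label{prop:transfer}
Suppose that $W\prec W'$ or $W'\prec W$. Let $0<\theta<1/10$ and $\omega_0>0$. Then there are a neighbourhood $\cU$ of $e$ in $G$, measurable sets $Y_\ell\subset Y$ with $\mu(Y_\ell)\to1$ as $\ell\to\infty$, and an open neighbourhood $N_\ell(y)$ of each $y\in Y_\ell$, such that the following holds.

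Let $y'\in\cU N_\ell(y)$ and $x\in\RR^2$, and put $X=\ell^{-1}(P(y',W)-x)$. Then $\Delta(y')$ is $(\theta\ell,\omega_0)$-dense, and there is a $\theta$-copy $\tilde S$ of $S(y,\ell,W')$ such that
\begin{enumerate}
\item $|(X\cap(1-\theta)B)\setminus\tilde S|\le\theta\ell^{4/3}$ if $W\prec W'$;
\item $|\tilde S\setminus X|\le\theta\ell^{4/3}$ if $W'\prec W$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), fix $0<\omega\le\min(\omega_0,1)$ such that the $2\omega$-neighbourhood of each smaller window lies in the corresponding larger one. In case (b), put $\omega=\ell^{-3/4}$. We may assume that $\ell$ is large.

Regard each point of $Z_\nu(y)$ as labelled by $\nu$, so that every $h\in L$ acts on labelled points, by an affine map depending on the label. For labelled points $z,z',z''$ consider the real analytic functions on $L$
\[
h\mapsto|\overline{hz}-\overline{hz'}|^2,\qquad
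h\mapsto\det\big(\overline{hz'}-\overline{hz},\ \overline{hz''}-\overline{hz}\big).
\]
Call $y$ \emph{generic} if, for all labelled points of $y$, each of these functions either vanishes identically or is nonzero at $h=e$. The labelled points of $y_0$ give countably many such functions, and $L$ is connected. So almost every $y$ is generic.

Let $y$ be generic, and take finitely many of its labelled points. Every $h$ close to $e$ preserves the coincidences and collinearities among their projections to $\RR^2$. By continuity it also preserves the orientations of triangles and the order of points on lines. Hence it preserves the vertices of every subset.

Let $Y_\ell$ be the set of generic $y$ for which $\Delta(y)$ is $(\theta\ell/4,\omega)$-dense. By lemma~\ref{lem:dense} we have $\mu(Y_\ell)\to1$. In case (b) this uses $\ell^{-2}\omega^{-m}\le\ell^{-1/2}$.

Let $R_0$ be so large that the $2$-neighbourhoods of all the windows lie in the ball of radius $R_0$, and put $F=\{|\bar z|\le\ell,\ |z^*|\le R_0\}$. For $y\in Y_\ell$, let $N_\ell(y)$ consist of the points $hy$, where $h$ ranges over an open neighbourhood of $e$ in $L$ so small that:
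\begin{itemize}
\item $\Delta(hy)$ is $(\theta\ell/4,\omega)$-dense;
\item for every label, $h$ and $h^{-1}$ move each point of $F$ by less than $\theta\ell/4$ in $\RR^2$ and by less than $\omega$ in $\RR^m$;
\item $h$ preserves coincidences and vertices, as above, among the labelled points of $y$ in $F$.
\end{itemize}
Let $\cU=\{g\in G:\|g^{\pm1}-1\|<\theta/4\}$, and let $y'=ghy$ with $g\in\cU$ and $h$ as above. Clearly $\Delta(y')$ is $(\theta\ell,\omega_0)$-dense.

Choose $\lambda\in\Delta(hy)$ with $|\bar\lambda-g^{-1}x|<\theta\ell/4$ and $|\lambda^*|<\omega$. The map $f(z)=g(hz+\lambda)$ is a bijection from $Z_\nu(y)$ onto $Z_\nu(y')$. For $z\in F$ we have
\[
|\overline{f(z)}-x-\bar z|<\theta\ell,\qquad|f(z)^*-z^*|<2\omega.
\]
Conversely, if $|\overline{f(z)}-x|\le(1-\theta)\ell$ and $f(z)^*\in W_\nu$, then $z\in F$.

Let $\tilde S$ be the set of points $\ell^{-1}(\overline{f(z)}-x)$, where $z\in Z_\nu(y)$, $|\bar z|\le\ell$ and $z^*\in W'_\nu$ for some $\nu$. Affine maps preserve vertices, so $\tilde S$ is a $\theta$-copy of $S(y,\ell,W')$.

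In case (a) the set in (1) or (2) is empty, by the choice of $\omega$. In case (b) each of its points comes from some $z\in Z_\nu(y)\cap F$ with $z^*$ within $2\omega$ of $\partial W_\nu$. By (\ref{eq:count}) and regularity, there are $O(\ell^2\omega)=O(\ell^{5/4})$ such points. This is less than $\theta\ell^{4/3}$ for large $\ell$.
\end{proof}

\section{A condition for contact in a good direction}

\begin{notation}\label{not:barrier}
From now on $W$ is fixed and $P$ denotes any translate of $P(W)$. No constant or threshold depends on the translate. A \emph{barrier} is a solution $E(t)$, $0\le t\le t_1$, of the flow which is smooth and of positive curvature on this closed interval. For a \emph{speed} $v>0$ we put
\[
\tau=vn^{-4/3}.
\]
This is the time allotted to one step of the peeling.

Choose $\omega_0>0$ such that $W_1$ contains a ball of radius $3\omega_0$, and put $\Pi=\{\bar z:z\in\Delta,\ |z^*|\le\omega_0\}$. Since $\Delta+z_1$ projects densely to $\RR^m$, there is a point $p_0$ with $p_0+\Pi+\Pi\subset P$. For large $n$, every translate of $\Pi$ has at least $c_0\eps^2n^2$ points in $\eps nB$, where $c_0>0$ is a constant.
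\end{notation}

\begin{proposition}\label{prop:outer}
Given a barrier $E$ and $\eps>0$, there are $\delta>0$ and $t_0>0$, not depending on $v$, such that the following holds for all large $n$. Let $\Omega$ be $(\delta,1)$-thin, and let $A\subset P$ satisfy $A+2\eps nB\subset nE(0)$. Then one of the following conditions is met.
\begin{enumerate}
\item $A_j\subset n(E(j\tau)+\eps B)$ whenever $j\tau\le t_1$.
\item There are $b\in\RR^2$, $t\in[t_0,t_1]$ and $\xi\notin\Omega$ such that $A_{\lfloor s/\tau\rfloor}\subset nE(s)+b$ for all $s\in[0,t]$, and $A_{\lfloor t/\tau\rfloor}$ contains the point of $\partial(nE(t)+b)$ with outer normal $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (1) fails. Then for each $b\in\Pi\cap\eps nB$ there is a least $t\in[0,t_1]$ such that $A_{\lfloor t/\tau\rfloor}$ is not contained in the interior of $nE(t)+b$. We have $t\ge t_0$, where $t_0$ is $\eps$ divided by the largest normal speed of $E$. By continuity, $A_{\lfloor t/\tau\rfloor}$ lies in $nE(t)+b$ and has a point $p$ on its boundary. Put $u(b)=p-b\in P-\Pi$.

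The map $b\mapsto u(b)$ is injective. Indeed, suppose that $u(b)=u(b')=u$. The curves $\partial(nE(t))$ are disjoint, so $b$ and $b'$ have the same time $t$. Both $u+b$ and $u+b'$ belong to $A_{\lfloor t/\tau\rfloor}$. Hence $u\pm(b-b')\in nE(t)$, and strict convexity gives $b=b'$.

The point of $\partial(nE(t))$ with normal $\xi$ is a Lipschitz function of $(\xi,t)$, with constant $O(n)$. The arcs forming $\Omega$ have length at least $1/n$. So the points with $\xi\in\Omega$ and $t\in[0,t_1]$ are covered by $O(\delta n^2)$ unit discs. The set $P-\Pi$ lies in a translate of a cut-and-project set, so these discs contain $O(\delta n^2)$ of its points. For small $\delta$ this is less than $c_0\eps^2n^2$. Therefore some $b$ has its contact in a direction $\xi\notin\Omega$, and (2) holds.
\end{proof}

\begin{proposition}\label{prop:inner}
Let a barrier $E$, numbers $\eps,v>0$ and $t_0\in(0,t_1)$, and a convex body $K\supset E(0)+\eps B$ be given. Put $A=P\cap nK$, and put $A_j=A$ for $j<0$. There are $\delta$ and $D$ such that, for all large $n$ and every $(\delta,D)$-thin set $\Omega$, one of the following conditions is met by some $b\in\eps nB$.
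\begin{enumerate}
\item For all integers $j$ with $0\le t_0+j\tau\le t_1$,
\begin{equation}\label{eq:inside}
\big(\Pi\cap nE(t_0+j\tau)\big)+b\subset A_j .
\end{equation}
\item There are $l\ge0$ with $t=t_0+l\tau\le t_1$, and $\xi\notin\Omega$, such that (\ref{eq:inside}) holds for $-t_0/\tau\le j\le l$, and $A_l$ lies in the supporting half-plane of $nE(t)+b$ with outer normal $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (1) fails for every $b\in(p_0+\Pi)\cap\eps nB$. For these $b$ the inclusion (\ref{eq:inside}) holds when $j\le0$. Let $l+1$ be the first index at which it fails. Then some vertex $p(b)$ of $A_l$ belongs to $(\Pi\cap nE(t))+b$, where $t=t_0+l\tau$.

The map $b\mapsto p(b)$ is injective. Indeed, if $p(b)=p(b')=p$, then $b$ and $b'$ have the same index $l$, and $p-b,\ p-b'\in\Pi\cap nE(t)$. By (\ref{eq:inside}) both $p\pm(b-b')$ lie in $A_l$. As $p$ is a vertex, $b=b'$.

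If all the outer normals of $\conv A_l$ at a vertex lie in $\Omega$, then so does the normal of the edge following that vertex. (A segment is regarded as having two edges.) By lemma~\ref{lem:edges}, with $D$ as given there, the number of such vertices for all $l\le t_1/\tau$ together is $O(\delta^{1/3}n^2)$. For small $\delta$ this is less than $c_0\eps^2n^2$. So for some $b$ the vertex $p(b)$ has an outer normal $\xi\notin\Omega$. Since $p(b)\in nE(t)+b$, condition (2) holds.
\end{proof}

\section{Proofs of the main results}

\subsection*{The critical speed}

For $0<\eta<1$ and a finite set $S$, let $T_\eta(S)$ be the least $j\geq0$ such that $(1-\eta)B\not\subset\conv S_j$. For a system of windows $W'$ define
\begin{align*}
\alpha_\eta(W')&=\sup\Big\{v>0:\ \limsup_{\ell\to\infty}\,\mu\big\{y:T_\eta(S(y,\ell,W'))\le\eta\ell^{4/3}/v\big\}>0\Big\},\\
\alpha(W')&=\inf_{0<\eta<1}\alpha_\eta(W')\in[0,\infty],
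\end{align*}
where $\sup\emptyset=0$. By lemma~\ref{lem:peel}(1), enlarging the windows cannot increase $\alpha$.

We study a contact in the following coordinates $(p_1,p_2)$. Let $E$ be a barrier, $t\in[t_0,t_1]$ with $t_0>0$, and $b\in\RR^2$. Let $\kappa$ be the curvature of $\partial E(t)$ at the point with outer normal $\xi$. Given $\ell$, $\beta\ge0$, $s\ge0$ and $h\in[-2,0]$, put
\begin{equation}\label{eq:gamma}
r=\Big(\frac{(1+\beta)n}{\kappa\ell}\Big)^{1/3},\qquad
\gamma=s\,v\,(1+\beta)^{1/3}\ell^{-4/3}.
\end{equation}
Let $\Psi$ be the affine map with linear part $\ell^{-1}a(r)k_\xi^{-1}$ which sends the point of $\partial(nE(t)+b)$ with normal $\xi$ to $(0,h+\gamma)$. Then for some $x$,
\[
\Psi(P)=\ell^{-1}(P(y',W)-x),\qquad\mbox{where } y'=a(r)k_\xi^{-1}y_0 .
\]

\begin{lemma}\label{lem:parabola}
Let $\ell$, $\beta$, $v$ be fixed and let $s$ remain bounded. As $n\to\infty$, the part of $\Psi(nE(t-s\tau)+b)$ in $\{p_2\le3\}$ converges in the Hausdorff metric to the corresponding part of
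\[
Q=\{p:\ p_2\ge h+(1+\beta)p_1^2/2\},
\]
uniformly in $\xi$, $t$, $b$, $s$ and $h$.
\end{lemma}

\begin{proof}
In the coordinates $(u_1,u_2)$ given by $k_\xi$ and centred at the point with normal $\xi$, the boundary of $nE(t)+b$ is $u_2=\kappa u_1^2/(2n)+O(|u_1|^3/n^2)$. Replacing $t$ by $t-s\tau$ changes the curvature by a factor $1+O(\tau)$. It moves the point with normal $\xi$ by $O(n\tau)$ tangentially, and by $(1+o(1))\,ns\tau\kappa^{1/3}$ outwards. Now substitute $p_1=u_1/(r\ell)$ and $p_2=h+\gamma+ru_2/\ell$, and use (\ref{eq:gamma}).
\end{proof}

\subsection*{Peeling is not slower than the critical speed}

\begin{proposition}\label{prop:fast}
Let a barrier $E$ and $\eps>0$ be given. Suppose that either
\begin{enumerate}
\item[(i)] $W\prec W'$ and $v<\alpha(W')$, or
\item[(ii)] $v$ is sufficiently small in terms of $W$, $E$ and $\eps$.
\end{enumerate}
Then condition~1 of proposition~\ref{prop:outer} holds for all large $n$ and all $A$ as in that proposition.
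\end{proposition}

\begin{proof}
Let $\delta$ and $t_0$ be as in proposition~\ref{prop:outer}.

\emph{Case (i).} Choose $v'$ and $\beta\in(0,1/2)$ with $v(1+\beta)^{1/3}<v'<\alpha(W')$. Put $\eta=\beta^2/6$, and choose $\theta\in(0,1/10)$ so small that
\begin{equation}\label{eq:theta1}
v(1+\beta)^{1/3}(\eta/v'+2\theta)<\eta-4\theta .
\end{equation}
Since $v'<\alpha_\eta(W')$, there are $\ell_i\to\infty$, with $\ell_i^{-4/3}\le\theta$, such that the sets
\[
\{y:T_\eta(S(y,\ell_i,W'))\le\eta\ell_i^{4/3}/v'\}
\]
have measures bounded away from $0$. For $y$ in the $i$-th set write $S=S(y,\ell_i,W')$ and $T=T_\eta(S)$. There is a unit vector $\zeta$ with $S_T\subset\{p:p\cdot\zeta<1-\eta\}$. These sets of $y$ are invariant under rotations, and so is $\mu$. So on a proportion at least $\theta/\pi$ of each set we can take $\zeta$ within $\theta$ of $-e_2$. Intersecting with the sets $Y_{\ell_i}$ of proposition~\ref{prop:transfer} and discarding finitely many $i$, we obtain $F_i\subset Y_{\ell_i}$ with $\inf_i\mu(F_i)>0$ on which
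\begin{equation}\label{eq:fastcell}
\begin{gathered}
T\le\eta\ell_i^{4/3}/v',\qquad S_T\subset\{p_2>-1+\eta-\theta\},\\
(1-\eta)B\subset\conv S_j\quad\mbox{for all $j<T$}.
\end{gathered}
\end{equation}

Apply proposition~\ref{prop:directions} to the open sets $O_i=\bigcup_{y\in F_i}N_{\ell_i}(y)$, with $\cU$ from proposition~\ref{prop:transfer}, with $D=1$, and with $J$ the set of curvatures of the barrier divided by $1+\beta$. This gives a finite set $I$ and thin sets $\Omega$. Suppose that condition~2 of proposition~\ref{prop:outer} holds for a large $n$. Then for some $i\in I$ and $y\in F_i$, with $\ell=\ell_i$ and $r$ as in (\ref{eq:gamma}), we have $y'=a(r)k_\xi^{-1}y_0\in\cU N_\ell(y)$.

Put $N=\lfloor\theta\ell^{4/3}\rfloor$ and $l=\lfloor t/\tau\rfloor-T-N$. Since $I$ is finite and $t\ge t_0$, we have $l\ge0$ for large $n$. Define $s$ by $t-s\tau=l\tau$, so that $s<T+N+1$, and take $h=-1+2\theta$. By (\ref{eq:theta1}) we have $\gamma<\eta-4\theta$. The contact point $(0,h+\gamma)$ belongs to $\Psi(A_{l+T+N})$, and
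\begin{equation}\label{eq:low}
h+\gamma<-1+\eta-2\theta .
\end{equation}

Let $H=\{p_2\le-1+\beta\}$. A point $p\in Q\cap H$ with $p_2=-1+u$ has $p_1^2\le2(u-2\theta)/(1+\beta)$ and $0\leq u\le\beta<1/2$. Therefore
\[
|p|^2\le1-u\beta/3-8\theta/3 .
\]
It follows that $Q\cap H$ lies in the interior of $(1-\theta)B$, and that $Q\cap\partial H$ lies in the interior of $(1-\eta-\theta)B$. Since $A_l\subset nE(l\tau)+b$, lemma~\ref{lem:parabola} gives for large $n$
\[
\Psi(A_l)\cap H\subset(1-\theta)B,\qquad
(\conv\Psi(A_l))\cap\partial H\subset(1-\eta-\theta)B .
\]

Let $\tilde S$ be the $\theta$-copy of $S$ which proposition~\ref{prop:transfer} provides for $X=\Psi(P)$. Deleting at most $N$ points from $\Psi(A_l)$, we get a set $A'$ with $A'\cap H\subset\tilde S$. By (\ref{eq:fastcell}), $\conv\tilde S_j$ contains $(1-\eta-\theta)B$ for $j<T$. So lemma~\ref{lem:peel}(4) gives $A'_T\cap H^\circ\subset\tilde S_T$. Using (\ref{eq:fastcell}) again, together with $\eta<\beta$, we get
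\[
A'_T\subset\{p_2>-1+\eta-2\theta\}.
\]
By lemma~\ref{lem:peel}(3), $\Psi(A_{l+T+N})$ lies in the same half-plane. This contradicts (\ref{eq:low}).

\emph{Case (ii).} Take large numbers $\ell_i\to\infty$, and let $O_i$ be the set of $y$ for which $\Delta(y)$ is $(\ell_i,1)$-dense. Apply proposition~\ref{prop:directions} with $\cU=\{g:\|g\|<2\}$, with $D=1$, and with $J$ the set of curvatures of the barrier. The resulting finite set $I$ does not depend on $v$. By (\ref{eq:count}) there is an integer $T$, also independent of $v$, such that every disc of radius $3\ell_i$ contains at most $T$ points of $P(y',W)$ whenever $i\in I$ and $y'\in\cU O_i$.

Suppose that condition~2 of proposition~\ref{prop:outer} holds. Take the corresponding $\ell=\ell_i$, and put $\beta=0$, $h=0$, $l=\lfloor t/\tau\rfloor-T$ and $s=t/\tau-l$. By lemma~\ref{lem:parabola}, for large $n$ the set $\Psi(A_l)$ has at most $T$ points in $\{p_2\le1\}$. Each step of the peeling removes a lowest point, so $\Psi(A_{l+T})$ has none there. But it contains the contact point $(0,\gamma)$, and $\gamma\le(T+1)v<1$ if $v$ is small. This is a contradiction.
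\end{proof}

\subsection*{Peeling is not faster than the critical speed}

\begin{proposition}\label{prop:slow}
Suppose that $W'\prec W$ and $v>\alpha(W')$. Then, in the situation of proposition~\ref{prop:inner}, condition~1 holds for all large $n$.
\end{proposition}

\begin{proof}
Choose $\eta$ and $v'$ with $\alpha_\eta(W')<v'<v$. Choose $\theta\in(0,1/10)$ with $\eta+\theta<1$ and
\begin{equation}\label{eq:theta2}
v(\eta/v'-2\theta)>\eta+5\theta .
\end{equation}
Apply proposition~\ref{prop:transfer} with $\omega_0$ as in notation~\ref{not:barrier}. By the definition of $\alpha_\eta$, the measure of
\[
F(\ell)=\{y\in Y_\ell:\ T_\eta(S(y,\ell,W'))>\eta\ell^{4/3}/v'\}
\]
tends to $1$. Take large numbers $\ell_i\to\infty$ with $\ell_i^{-4/3}\le\theta$, and put $O_i=\bigcup_{y\in F(\ell_i)}N_{\ell_i}(y)$. Apply proposition~\ref{prop:directions} with $\cU$ from proposition~\ref{prop:transfer}, with $\delta$ and $D$ from proposition~\ref{prop:inner}, and with $J$ the set of curvatures of the barrier.

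Suppose that condition~2 of proposition~\ref{prop:inner} holds for a large $n$. Take $\beta=0$. Then $y'\in\cU N_\ell(y)$ for some $\ell=\ell_i$ with $i\in I$, and some $y\in F(\ell)$. Put
\[
N=\lfloor\theta\ell^{4/3}\rfloor,\qquad s=T=\lfloor\eta\ell^{4/3}/v'\rfloor-N,\qquad h=-1-4\theta .
\]
By (\ref{eq:theta2}) we have $\gamma>\eta+5\theta$. So the last part of condition~2 gives
\begin{equation}\label{eq:high}
\Psi(A_l)\subset\{p_2\ge h+\gamma\}\subset\{p_2>-1+\eta+\theta\}.
\end{equation}

A disc $\rho B$ lies in the interior of $Q=\{p_2\ge-1-4\theta+p_1^2/2\}$ whenever $(\rho^2-1)/2<4\theta$. This holds for $\rho=1+3\theta$. So by lemma~\ref{lem:parabola}, for large $n$,
\[
(1+3\theta)B\subset\Psi(nE(t-T\tau)+b).
\]
Since $\Delta(y')$ is $(\theta\ell,\omega_0)$-dense, the set $\Psi(\Pi+b)$ meets every disc of radius $\theta$. Hence its points in $(1+3\theta)B$ have a convex hull containing $(1+\theta)B$. By (\ref{eq:inside}) with $j=l-T$, these points belong to $\Psi(A_{l-T})$. By lemma~\ref{lem:peel}(2) it follows that $\Psi(A_{l-T})$ contains $X\cap(1+\theta)B$, where $X=\Psi(P)$.

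Let $\tilde S\subset(1+\theta)B$ be the $\theta$-copy given by proposition~\ref{prop:transfer}. All but at most $N$ of its points lie in $X$. By parts (1) and (3) of lemma~\ref{lem:peel},
\[
\conv\Psi(A_l)\supset\conv(\tilde S\cap X)_T\supset\conv\tilde S_{T+N}\supset(1-\eta-\theta)B .
\]
The last inclusion holds because $T+N<T_\eta(S(y,\ell,W'))$. This contradicts (\ref{eq:high}).
\end{proof}

\subsection*{\it Proof of theorems~\ref{thm:main} and~\ref{thm:family}.}

Put
\[
\alpha^-=\sup\{\alpha(W'):W\prec W'\},\qquad
\alpha^+=\inf\{\alpha(W'):W'\prec W\}.
\]
Proposition~\ref{prop:fast} applies to every $v<\alpha^-$, and proposition~\ref{prop:slow} to every $v>\alpha^+$.

\begin{claim}\label{claim:finite}
We have $\alpha^-<\infty$ and $\alpha^+>0$.
\end{claim}

Let $A=P\cap nB$. Let $E$ be the barrier of concentric discs whose radius decreases from $2$ to $1/2$ in time $t_1$, and let $\eps=1/20$. Whenever proposition~\ref{prop:fast} applies to $v$, for large $n$ the set $A$ is peeled into $0.6\,nB$ within $t_1n^{4/3}/v$ steps. This removes a number of points of order $n^2$, while by lemma~\ref{lem:edges} each step removes $O(n^{2/3})$. So $v$ is bounded, and $\alpha^-<\infty$.

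By case (ii) of proposition~\ref{prop:fast}, the above does happen for some $v>0$. Suppose that $\alpha^+=0$. Apply proposition~\ref{prop:slow} to the barrier starting from $0.9\,B$, with small $t_0$ and with a speed much smaller than $v$. It shows that points outside $0.7\,nB$ survive $t_1n^{4/3}/v$ steps. This contradiction proves the claim.

\begin{claim}\label{claim:follows}
If $\alpha^+\le\alpha^-$, then $P(W)$ follows the flow with constant $c=1/\alpha^+$.
\end{claim}

By claim~\ref{claim:finite} we have $0<c<\infty$. Since $P$ is an arbitrary translate, we may assume that $0$ is an interior point of $K$. Let $A=P\cap nK$ and $j=\lfloor ctn^{4/3}\rfloor$, so that $j\tau=cvt+o(1)$.

Given $\lambda>1$, for all small $t_2>0$ and $\eps>0$ the barrier $E(t)=\lambda K(t_2+\lambda^{-4/3}t)$ satisfies $E(0)\supset K+2\eps B$. So for $v<1/c$ and large $n$, proposition~\ref{prop:fast} gives
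\[
n^{-1}A_j\subset E(j\tau)+\eps B .
\]
On the other hand, given $t_2>0$, the barrier $E(t)=K(t_2+t)$ satisfies $E(0)+\eps B\subset K$ for all small $\eps$. The set $\Pi$ meets all discs of a fixed radius. So for $v>1/c$ and large $n$, proposition~\ref{prop:slow} gives
\[
K(t_2+t_0+j\tau)\subset n^{-1}\conv A_j+2\eps B .
\]
Let $\lambda\to1$, $v\to1/c$ and $t_0,t_2,\eps\to0$. Since $K(t)$ is uniformly continuous in $t$, we obtain the first limit in definition~\ref{def:follows}, with the stated uniformity. It implies that $\liminf n^{-4/3}\lay(A)\ge ct_K$.

Now apply this limit to discs. There are $\rho_0$ and $C$ such that, for any disc of radius $\rho\ge\rho_0$, the points of $P$ in it are peeled into the concentric disc of radius $\rho/2$ within $C\rho^{4/3}$ steps. Iterating, we see that the points of $P$ in any disc of radius $\rho\geq1$ have $O(\rho^{4/3})$ layers. Given $\eps>0$, for $t$ close to $t_K$ and large $n$ the set $A_j$ lies in a disc of radius $\eps n$. Hence
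\[
\lay(A)\le\big(ct_K+O(\eps^{4/3})\big)n^{4/3}.
\]
This proves the claim.

Under the hypothesis of theorem~\ref{thm:main} we have $W\prec W$. Thus $\alpha^+\le\alpha(W)\le\alpha^-$, and the theorem follows from claim~\ref{claim:follows}.

In theorem~\ref{thm:family} the function $s\mapsto\alpha(W(s))\in[0,\infty]$ is nonincreasing, so it is continuous outside a countable set. At a point of continuity, the system $W=W(s)$ satisfies
\[
\alpha^+\le\lim_{s'\uparrow s}\alpha(W(s'))=\lim_{s'\downarrow s}\alpha(W(s'))\le\alpha^- ,
\]
and claim~\ref{claim:follows} applies.

Finally, given any $W$, let $W_\nu(s)$ be the ball of radius $s$ about a fixed interior point of $W_\nu$. There are non-exceptional values $s$ and $s'$ with $P(W(s))\subset P(W)\subset P(W(s'))$. The last assertion of theorem~\ref{thm:family} now follows from lemma~\ref{lem:peel}(1). \qed

\subsection*{\it Proof of corollary~\ref{cor:penrose}.}

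By de Bruijn~\cite{dB} (see also \cite[Section~7.3]{BG}), the vertex set of a nonsingular rhombic Penrose tiling is, up to a rigid motion, a set $P(W)$ with $m=2$, $q=4$ and pentagonal windows. Here $\Delta$ is the Minkowski embedding of the ideal $(1-\zeta)\ZZ[\zeta]$, where $\zeta=e^{2\pi i/5}$. So theorem~\ref{thm:main} applies to one such tiling.

After a rotation, every finite patch of any other Penrose tiling occurs as a translate in this one. The flow commutes with rotations, and the convergence in definition~\ref{def:follows} is uniform over translates. Hence the same constant serves for all Penrose tilings. \qed

\begin{thebibliography}{99}

\bibitem{And96} B.~Andrews, Contraction of convex hypersurfaces by their affine normal, \emph{J. Differential Geom.} {\bf 43} (1996), 207--230.

\bibitem{And00} B.~Andrews, Motion of hypersurfaces by Gauss curvature, \emph{Pacific J. Math.} {\bf 195} (2000), 1--34.

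\bibitem{BG} M.~Baake and U.~Grimm, \emph{Aperiodic Order, Vol.~1}, Cambridge University Press, 2013.

\bibitem{BS} G.~Barles and P.~E.~Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, \emph{Asymptotic Anal.} {\bf 4} (1991), 271--283.

\bibitem{dB} N.~G.~de Bruijn, Algebraic theory of Penrose's non-periodic tilings of the plane I, II, \emph{Indag. Math.} {\bf 43} (1981), 39--66.

\bibitem{CS} J.~Calder and C.~K.~Smart, The limit shape of convex hull peeling, \emph{Duke Math. J.} {\bf 169} (2020), 2079--2124.

\bibitem{Cassels} J.~W.~S.~Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CJK} I.~Choi, W.~Joo and M.~Kim, The layer number of $\alpha$-evenly distributed point sets, \emph{Discrete Math.} {\bf 343} (2020), 112029.

\bibitem{Dalal} K.~Dalal, Counting the onion, \emph{Random Structures Algorithms} {\bf 24} (2004), 155--165.

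\bibitem{EHN} D.~Eppstein, S.~Har-Peled and G.~Nivasch, Grid peeling and the affine curve-shortening flow, \emph{Exp. Math.} {\bf 29} (2020), 306--316.

\bibitem{HL} S.~Har-Peled and B.~Lidick\'y, Peeling the grid, \emph{SIAM J. Discrete Math.} {\bf 27} (2013), 650--655.

\bibitem{Jarnik} V.~Jarn\'\i k, \"Uber die Gitterpunkte auf konvexen Kurven, \emph{Math. Z.} {\bf 24} (1926), 500--518.

\bibitem{MS} J.~Marklof and A.~Str\"ombergsson, Free path lengths in quasicrystals, \emph{Comm. Math. Phys.} {\bf 330} (2014), 723--755.

\bibitem{Moore} C.~C.~Moore, Ergodicity of flows on homogeneous spaces, \emph{Amer. J. Math.} {\bf 88} (1966), 154--178.

\bibitem{Ratner} M.~Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, \emph{Duke Math. J.} {\bf 63} (1991), 235--280.

\bibitem{RRS} G.~Rote, M.~R\"uber and M.~Saghafian, Grid peeling of parabolas, in \emph{40th International Symposium on Computational Geometry}, LIPIcs {\bf 293} (2024); arXiv:2402.15787.

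\bibitem{Shah} N.~A.~Shah, Limit distributions of expanding translates of certain orbits on homogeneous spaces, \emph{Proc. Indian Acad. Sci. Math. Sci.} {\bf 106} (1996), 105--125.

\bibitem{Yan} S.~Yan, Sharp bounds for the layer number of integer grids, arXiv:2607.24383 (2026).

\end{thebibliography}

\end{document}
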